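\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,enumitem,algorithm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}{Problem}
\newcommand{\cut}{\mathbf{cut}}
\newcommand{\sep}{\mathbf{sep}}
\newcommand{\load}{\mathbf{load}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}

\title{Breaking the Square-root Barrier for Minimum Hypergraph Bisection}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Minimum hypergraph bisection asks for a split of $n$ nodes into two equal halves that cuts the least total hyperedge weight. To our knowledge, the best approximation ratio for it is the $\tilde O(\sqrt n)$ bound of R\"acke, Schwartz, and Stotz from 2018. This paper gives a randomized polynomial-time $\tilde O(n^{c})$-approximation with exact balance, where $c=(3-\sqrt5)/2<0.382$. The same ratio holds for cuts of any prescribed size, for cardinality-based submodular cut functions, and for vertex bisection in graphs with arbitrary costs. The method uses the flow-based cut-matching algorithm for hypergraph ratio cuts as a subroutine. A maximum flow in an auxiliary directed graph either cuts out a cluster cheaply or ties it to the hyperedges around it, and we use these ties to find clusters that can share the cost of a cut. The known conditional lower bound is $n^{1/4-\varepsilon}$, so the optimal exponent remains undetermined.
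\end{abstract}

\section{Introduction}

Many partitioning tasks involve objects that interact in groups, such as gates on a common wire or rows of a sparse matrix that share a column. Dividing such a system between two machines of equal capacity, while splitting as few groups as possible, is the \emph{minimum hypergraph bisection} problem. For graphs, bisection has an $O(\log n)$-approximation~\cite{racke08}. For hypergraphs, polylogarithmic ratios follow from ratio cut algorithms~\cite{lm,veldt} if the two sides may differ in size by a constant factor. Exact balance in hypergraphs is much less well understood.

\paragraph{Previous work and existing limitations.}
R\"acke, Schwartz, and Stotz~\cite{rss} gave an $\tilde O(\sqrt n)$-approximation. They also showed that no $n^{1/4-\varepsilon}$-approximation exists under the hypergraph Dense versus Random conjecture. Their algorithm first loses a factor of about $n/k$ to reduce to solutions with $k$ nodes, and then loses a factor of about $k$ to find such a solution. The two losses meet at $\sqrt n$. The same bound appears for size-constrained minimization of a general submodular function, where it is essentially optimal given only a value oracle~\cite{sf}.

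The square root has been beaten for \emph{minimum $k$-union}, the problem of choosing $k$ sets with the smallest union~\cite{cdm}. That problem has two convenient features. Every element that a solution touches must be paid for, and a solution that is too large can be trimmed for free. Bisection has neither. A hyperedge inside one side costs nothing, and moving a single node can raise the cut by an arbitrary factor.

\paragraph{The present work: exact balance below the square root.}
This paper shows that $\sqrt n$ is not the right answer for hypergraph bisection. Table~\ref{tab:comp} compares the new guarantee with earlier ones.

\begin{table}[t]
\centering
\caption{Approximation guarantees for hypergraph partitioning with $n$ nodes. The notation $\tilde O$ hides polylogarithmic factors.}
\label{tab:comp}
\smallskip
\begin{tabular}{llll}
\toprule
Method & Guarantee & Problem & Main technique\\
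\midrule
Louis--Makarychev~\cite{lm} & $O(\sqrt{\log n})$ & Ratio cut & SDP relaxation\\
Veldt~\cite{veldt} & $O(\log n)$ & Ratio cut & Cut-matching\\
R\"acke--Schwartz--Stotz~\cite{rss} & $\tilde O(n^{1/2})$ & Bisection & Sparse cuts + graph reduction\\
\textbf{This paper} & $\tilde O(n^{0.382})$ & \textbf{Bisection} & Repeated max-flow + exchange\\
\bottomrule
\end{tabular}
\end{table}

We use Veldt's cut-matching algorithm~\cite{veldt} as a subroutine, and our flow procedure resembles its central step. That step replaces hyperedges by directed gadgets and solves one maximum flow problem, whose outcome is useful either way: a small flow yields a good cut, and a large flow yields a bipartite graph embedded in the hypergraph. There, the bipartite graphs certify a lower bound. We use flows to search for a solution. If many clusters of an optimal solution each send a large flow across the same small cut, then some hyperedge of that cut receives flow from many of them. Guessing this hyperedge exposes a group of clusters that can be cut out together. To summarize:
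\begin{itemize}[itemsep=0pt,leftmargin=14pt]
\item We build an expander hierarchy that divides an unknown optimal solution into pieces, each of which nearly fills a known cluster (Lemma~\ref{lem:pieces}).
\item We give a flow procedure that cheaply disconnects many small components, which can substitute for the small pieces (Lemmas~\ref{lem:free} and~\ref{lem:reservoir}).
\item We show that the substitution can preserve the size of the solution exactly, leaving a problem that dynamic programming solves (Lemma~\ref{lem:exchange}).
\item Recursing on the large pieces gives the ratio $\tilde O(n^{(3-\sqrt5)/2})$ (Theorem~\ref{thm:main}). It extends to generalized cut functions and to vertex bisection (Section~\ref{sec:ext}).
\end{itemize}

\section{Preliminaries and Related Work}

Let $H=(V,E)$ be a hypergraph with positive integer hyperedge weights $w$ and nonnegative integer node weights $\pi$. We extend weights to sets by summation and write $n=\pi(V)$. A hyperedge is \emph{cut} by $S$ if it meets both $S$ and $V\setminus S$, and $\cut_H(S)$ is the total weight of such hyperedges. We write $H[K]$ for the hypergraph on $K$ with the hyperedges contained in $K$, and $H-Y$ for the result of deleting the hyperedges in $Y$.

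\begin{center}
\fbox{\parbox{0.92\linewidth}{
\begin{problem}\label{prob}
Given $H$, $\pi$, and an integer $k$, find a set $S\subseteq V$ with $\pi(S)=k$ that minimizes $\cut_H(S)$.
\end{problem}}}
\end{center}

Bisection is the case $\pi\equiv1$ and $k=n/2$. Feasibility is a subset-sum problem with total $n$, so we discard infeasible targets without further comment. Let $N$ bound $|V|$, $|E|$, $n$, and $w(E)$ in the original input. Polynomial time means polynomial in $N$, and Section~\ref{sec:ext} removes the dependence on large hyperedge weights. We fix $\ell=\lceil\log_2N\rceil+\ell_0$, where $\ell_0$ is a sufficiently large constant. The value of $\ell$ does not change in recursive calls.

\subsection{Hypergraph expansion}

The \emph{expansion} of $H$ is the minimum of $\cut_H(A)/\pi(A)$ over sets with $0<\pi(A)\le n/2$. It is infinite if there is no such set.

\begin{theorem}[Veldt~\cite{veldt}]\label{thm:ratio}
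For some $\gamma=O(\ell)$, a randomized polynomial-time algorithm finds, with high probability, a set $A$ with $0<\pi(A)\le n/2$ whose ratio $\cut_H(A)/\pi(A)$ is at most $\gamma$ times the expansion of $H$, provided the expansion is finite.
\end{theorem}

The result in~\cite{veldt} is stated for connected hypergraphs with positive node weights, and the general case follows. Ignore components of weight zero. If two components remain, the lighter one has ratio zero. Otherwise add $\eta=N^{-O(1)}$ to every node weight. For small enough $\eta$, a cut with a side of original weight zero has too large a ratio to be returned, and every other ratio changes by at most a factor of two.

This is our only randomized subroutine for Problem~\ref{prob}. By repeating each call and keeping the best answer, we may assume that all calls succeed.

\subsection{Flows in an auxiliary graph}

Let $\cK$ be a family of disjoint node sets with union $W$. For $A\subseteq W$, let $\partial_\cK(A)$ consist of the hyperedges that meet $A$ but are not contained in $A\cap K$ for any $K\in\cK$. The \emph{separation cost} of $A$ is $\sep_\cK(A)=w(\partial_\cK(A))$. After $\partial_\cK(A)$ is deleted, the component of each node of $A$ lies within one member of $\cK$. If $\cK$ has a single member, then $\sep_\cK(A)=\cut_H(A)$.

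Call a hyperedge that meets $W$ \emph{internal} if it lies in a member of $\cK$, and \emph{external} otherwise. Given rewards $p\colon W\to\mathbb Q_{\ge0}$, we construct a directed graph $G(H,\cK,p)$ from the gadgets of~\cite{lawler,veldt}:
\begin{itemize}[itemsep=0pt]
\item Add a source $s$, a sink $t$, and an arc $(s,v)$ of capacity $p(v)$ for each $v\in W$.
\item For each hyperedge $e$ meeting $W$, add nodes $e'$ and $e''$, an arc $(e',e'')$ of capacity $w(e)$, and infinite arcs $(v,e')$ for $v\in e\cap W$.
\item If $e$ is internal, add infinite arcs $(e'',v)$ for $v\in e$. If $e$ is external, add an infinite arc $(e'',t)$.
\end{itemize}

\begin{lemma}\label{lem:flow}
The maximum flow value in $G(H,\cK,p)$ is $\min_{A\subseteq W}\bigl(\sep_\cK(A)+p(W\setminus A)\bigr)$, and a minimum cut gives a minimizer $A$. This set satisfies $\sep_\cK(A)\le p(A)$, and $p(U\setminus A)\le\sep_\cK(U)$ for every $U\subseteq W$.
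\end{lemma}
\begin{proof}
Consider a finite cut whose source side meets $W$ in $A$. For every $e$ meeting $A$, the node $e'$ is on the source side. The node $e''$ can join it exactly when $e$ is internal and contained in $A$. The cheapest such cut therefore has value $\sep_\cK(A)+p(W\setminus A)$. Comparing a minimizer $A$ with $\emptyset$ gives the first inequality. Comparing it with $A\cup U$, and using $\sep_\cK(A\cup U)\le\sep_\cK(A)+\sep_\cK(U)$, gives the second.
\end{proof}

\subsection{Cut trees}

Every hypergraph has a \emph{Gomory--Hu tree} $T$, which is computable in polynomial time~\cite{gh,gr}; see~\cite{pkyy} for recent fast constructions. This is an edge-weighted tree on $V$ with the following property. For each tree edge $uv$, the two sides of $T-uv$ form a minimum cut of $H$ separating $u$ from $v$, and the weight of $uv$ is the value of that cut.

We use three consequences. First, every tree edge cut by $S$ has weight at most $\cut_H(S)$. Second, $\cut_H(S)\le\cut_T(S)$. Indeed, a hyperedge cut by $S$ has two nodes whose tree path contains an edge cut by $S$, and the hyperedge counts toward the weight of that edge. Third, dynamic programming minimizes $\cut_T$ over sets of a given weight, with one node forbidden if desired.

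\begin{lemma}\label{lem:base}
For $n\ge1$, minimizing $\cut_T$ over sets of weight $k$ is an $n$-approximation for Problem~\ref{prob}.
\end{lemma}
\begin{proof}
Let $S$ be optimal. The tree edges cut by $S$ divide $T$ into subtrees. While one of these has weight zero, move it to the other side. This preserves $\pi(S)$ and only removes edges from the tree cut. In the end there are at most $n$ subtrees, so fewer than $n$ tree edges are cut. Each has weight at most the optimum.
\end{proof}

\subsection{Related work}

Polylogarithmic approximations for graph bisection are due to Feige and Krauthgamer~\cite{fk} and R\"acke~\cite{racke08}. Veldt's algorithm extends the cut-matching game of Khandekar, Rao, and Vazirani~\cite{krv}. The closest work to ours is~\cite{rss}, and our outermost step, which reduces to solutions of small weight, is the first phase of their algorithm.

Several other ingredients have earlier sources. Hierarchies of well-connected clusters go back to R\"acke~\cite{racke02}. Improving a sparse cut by a maximum flow inside its smaller side is due to Lang and Rao~\cite{lr}. Paying for popular elements and then guessing one element of the optimal cover is the simplest step of the log-density method~\cite{bccfv,cdm}. That method works on a given set system. Here the set system has to be produced by flows, and it describes the optimal cut only approximately. Finally, Lemma~\ref{lem:sums} is a folklore pigeonhole argument of the kind used for subset sum~\cite{pisinger}.

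\section{Hypergraph Expander Hierarchies}

An expander decomposition bounds the total weight of the hyperedges between clusters. That bound is too weak for a small solution, which could contain all of those hyperedges. We begin with a decomposition that satisfies the bound inside every set.

\subsection{A decomposition with a local guarantee}

\begin{lemma}\label{lem:decomp}
Given $\theta>0$ and $n\ge1$, we can partition $V$ in polynomial time into clusters of positive weight such that:
\begin{enumerate}[label=(\alph*),itemsep=0pt]
\item For every cluster $K$, the expansion of $H[K]$ is at least $\theta/\gamma$.
\item For every $S\subseteq V$, the hyperedges contained in $S$ but in no cluster have total weight at most $\ell\,(\theta\pi(S)+\cut_H(S))$.
\end{enumerate}
\end{lemma}
\begin{proof}
Start from the single part $V$. For a part $C$, apply Theorem~\ref{thm:ratio} to $H[C]$. If it returns no set of ratio less than $\theta$, then $C$ satisfies (a) and becomes a cluster. Otherwise let $A_0$ be the returned set. Use Lemma~\ref{lem:flow} to find $A\subseteq A_0$ minimizing $\cut_{H[C]}(A)-\theta\pi(A)$. The minimum is negative, so $0<\pi(A)\le\pi(C)/2$. Replace $C$ by $A$ and $C\setminus A$, and continue.

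Fix $S$ and consider one split. Let $x$ be the weight of the hyperedges of $H[C]$ that are cut by $A$ and contained in $S$. None of them meets $A\setminus S$. Any hyperedge of $H[C]$ that is cut by $A\setminus S$ but not by $A$ lies inside $A$ and is cut by $S$. Therefore
\[
\cut_{H[C]}(A\setminus S)\le\cut_{H[C]}(A)-x+\cut_{H[A]}(S\cap A).
\]
The choice of $A$ gives $\cut_{H[C]}(A)\le\cut_{H[C]}(A\setminus S)+\theta\pi(S\cap A)$. Together these yield
\[
x\le\theta\pi(S\cap A)+\cut_{H[A]}(S\cap A).
\]
A node or hyperedge lies in the lighter side $A$ of at most $\log_2n\le\ell$ splits. Summing over all splits proves (b).
\end{proof}

\subsection{Dividing a solution into pieces}\label{sec:pieces}

Fix a target $k\ge1$ and a number $\Lambda>0$. Let $S^*$ be any set with $\pi(S^*)=k$ and $\cut_H(S^*)\le\Lambda$. The algorithm knows $k$ and $\Lambda$ but not $S^*$. Define
\[
L=\lceil\log_2(8\gamma k)\rceil+1=O(\ell),\qquad
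\theta_i=\frac{2^i\Lambda}{k},\qquad
\rho=18\gamma L\ell\Lambda=O(\ell^3\Lambda).
\]
Let $\cP_0=\{V\}$. For $i=1,\dots,L$, obtain $\cP_i$ by applying Lemma~\ref{lem:decomp} with parameter $\theta_i$ to $H[K]$ for each $K\in\cP_{i-1}$. We regard the clusters as the nodes of a rooted tree, with $\cP_i$ at level $i$.

A cluster $K$ at level at least one is \emph{full} if $\pi(K\setminus S^*)\le\pi(K)/8$. A \emph{home cluster} is a full cluster with no full proper ancestor, and its \emph{piece} is $P_K=S^*\cap K$. Home clusters are pairwise disjoint, and their total weight is at most $8k/7$.

\begin{lemma}\label{lem:pieces}
The pieces have total weight $k$. The hyperedges that meet some piece without being contained in it have total weight at most $\rho$. In particular, every union of pieces has cut value at most $\rho$.
\end{lemma}
\begin{proof}
Let $\cP_i'$ consist of the clusters of $\cP_i$ that are not full and have no full ancestor, with $\cP_0'=\{V\}$. Let $k_i$ be the total weight of $S^*$ in these clusters. For $i\ge1$ and $K\in\cP_i'$, both $K\cap S^*$ and $K\setminus S^*$ have weight at least $\pi(K\cap S^*)/8$. Lemma~\ref{lem:decomp}(a) then gives
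\[
\cut_{H[K]}(S^*\cap K)\ge\frac{\theta_i}{8\gamma}\,\pi(K\cap S^*).
\]
The left-hand sides sum to at most $\Lambda$, so $k_i\le8\gamma k/2^i$. This bound also holds for $i=0$. Since $k_L<1$, we have $k_L=0$, which proves the first claim.

Suppose that $e$ meets $P_K$ and is not contained in it. The hyperedges cut by $S^*$ have weight at most $\Lambda$, so assume $e\subseteq S^*$. Then $e\not\subseteq K$. Let $i$ be the first level at which no cluster contains $e$. The cluster at level $i-1$ that contains $e$ is a proper ancestor of $K$, so it belongs to $\cP_{i-1}'$. Apply Lemma~\ref{lem:decomp}(b) in each member of $\cP_{i-1}'$. The hyperedges accounted for at level $i$ weigh at most
\[
\ell\,(\theta_ik_{i-1}+\Lambda)\le\ell\,(16\gamma+1)\Lambda .
\]
Summing over the $L$ levels and adding $\Lambda$ gives at most $\rho$.
\end{proof}

\section{Freeing Small Components with Flows}

Throughout this section, $\alpha$ is a positive integer with $n\le\alpha^3$. A node set is \emph{light} if its weight is at most $\alpha$, and \emph{heavy} otherwise. A hyperedge set $Y$ \emph{frees} a node if the node lies in a light component of $H-Y$. Once $Y$ is paid for, light components can change sides at no further cost.

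\subsection{The cut-or-flow procedure}

Let $\sigma$ be an integer with $\alpha\le\sigma\le\alpha^2$, and let $Q$ be a set of nodes that have already been counted. A \emph{batch} is a pair $(Y,B)$ in which $B\subseteq V\setminus Q$, the set $Y$ frees every node of $B$, and
\begin{equation}\label{eq:batch}
0<\pi(B)\le2\sigma,\qquad w(Y)\le150\,\alpha\rho\,\frac{\pi(B)}{\sigma}.
\end{equation}
Algorithm~\ref{alg:free} searches for a batch. Its input is a family $\cK$ of disjoint light sets of positive weight, each satisfying $\pi(K\cap Q)\le\pi(K)/8$.

\begin{algorithm}[t]
\caption{\textsc{CutOrFree}$(\cK,Q,\sigma)$}\label{alg:free}
\begin{enumerate}[itemsep=2pt,leftmargin=18pt]
\item Set $\lambda=16\alpha\rho/\sigma$, $\tau=n/\sigma$, and $Y_0=\emptyset$. All values $x_K(e)$ start at zero. Write $\load(e)=\sum_Kx_K(e)$.
\item For each $K\in\cK$ in turn, compute a maximum flow in $G(H-Y_0,\{K\},\lambda\pi)$.
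\begin{itemize}[itemsep=0pt]
\item If its value is less than $\lambda\pi(K)/2$, call $K$ \emph{cheap} and store the minimizer $A_K$.
\item Otherwise, for each external $e$, let $x_K(e)$ be the flow on $(e',e'')$ divided by $w(e)$. Then add to $Y_0$ every $e$ with $\load(e)\ge\tau$.
\end{itemize}
\item If the cheap sets have total weight at least $\sigma/2$, select some of them with total weight in $[\sigma/2,3\sigma/2]$. Let $Y$ consist of $Y_0$ and the hyperedges cut by the selected sets $A_K$. Let $B$ be the union of these $A_K$ minus $Q$. Return $(Y,B)$.
\item For each hyperedge $h$, define rewards that vanish on $Q$ and satisfy
\[
p_h(v)=\frac{\rho}{\alpha}\,x_K(h)\,\frac{\pi(v)}{\pi(K)}\qquad(v\in K\setminus Q).
\]
Find the minimizer $A$ in $G(H,\cK,p_h)$. If $\sep_\cK(A)<p_h(A)$, set $Y=\partial_\cK(A)$ and $B=A\setminus Q$. If also $\pi(B)>2\sigma$, shrink $B$ to have weight in $[\sigma,2\sigma]$. Return the first pair $(Y,B)$ obtained in this way.
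\item Report failure.
\end{enumerate}
\end{algorithm}

\begin{lemma}\label{lem:free}
Any pair returned by \textsc{CutOrFree} is a batch. The procedure does not fail if there are a subfamily $\cG\subseteq\cK$ of total weight at least $\sigma$ and a set $U\subseteq\bigcup\cG$ such that
\[
\sep_\cK(U)\le\rho\qquad\text{and}\qquad\pi(K\setminus U)\le\pi(K)/8\quad\text{for all }K\in\cG .
\]
\end{lemma}
\begin{proof}
\emph{The output is a batch.} The selections in Steps 3 and 4 are possible because every member of $\cK$ has weight at most $\alpha\le\sigma$. In both steps $Y$ frees $B$, since the members of $\cK$ are light. The flows in Step 2 have total value at most $\lambda n$. Hence
\[
\tau\,w(Y_0)\le\sum_ew(e)\load(e)\le\lambda n,
\]
and $w(Y_0)\le16\alpha\rho$. Each $x_K(e)$ is at most one, and a hyperedge in $Y_0$ receives no further flow. Every load is therefore at most $\tau+1\le2\alpha^2$.

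For a cheap set $K$, Lemma~\ref{lem:flow} gives $\cut_{H-Y_0}(A_K)<\lambda\pi(K)/2$ and $\pi(K\setminus A_K)<\pi(K)/2$. The first inequality remains true as $Y_0$ grows. In Step 3 we obtain
\[
w(Y)\le16\alpha\rho+\frac{\lambda}{2}\cdot\frac{3\sigma}{2}=28\alpha\rho,
\qquad\frac{3\sigma}{16}\le\pi(B)\le\frac{3\sigma}{2},
\]
which implies~\eqref{eq:batch}. In Step 4, before any shrinking,
\[
w(Y)<p_h(A)\le\frac{\rho}{\alpha}\min\{\pi(B),\load(h)\}
\le\min\Bigl\{\alpha\rho\,\frac{\pi(B)}{\sigma},\ 2\alpha\rho\Bigr\}.
\]
In particular $\pi(B)>0$. The first bound gives~\eqref{eq:batch} if $B$ is not shrunk, and the second gives it otherwise.

\emph{The procedure succeeds.} Suppose that Step 3 does not return. The members of $\cG$ that are not cheap then have total weight more than $\sigma/2$. Let $R=\partial_\cK(U)$, and let $\rho_K$ be the weight of the hyperedges of $R$ contained in $K$. Thus $\sum_K\rho_K\le w(R)\le\rho$.

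Take $K\in\cG$ that is not cheap, and decompose its flow into paths and cycles. Each path ends by crossing the gadget of an external hyperedge. Paths that start in $K\setminus U$ carry at most $\lambda\pi(K)/8$. A path that starts in $U$ and later visits $K\setminus U$ crosses the gadget of an internal hyperedge of $R$, so these paths carry at most $\rho_K$. Every other path enters its external hyperedge from a node of $U$, and that hyperedge belongs to $R$. It follows that
\[
\sum_{e\in R}w(e)\,x_K(e)\ge\frac38\lambda\pi(K)-\rho_K .
\]
Summing over these sets gives
\[
\sum_{e\in R}w(e)\sum_{K\in\cG}x_K(e)\ge\frac3{16}\lambda\sigma-\rho=3\alpha\rho-\rho\ge2\alpha\rho .
\]
Since $w(R)\le\rho$, some $h\in R$ has $\sum_{K\in\cG}x_K(h)\ge2\alpha$. The set $U\setminus Q$ contains at least three quarters of the weight of each $K\in\cG$. Hence $p_h(U)\ge3\rho/2>\sep_\cK(U)$, and the minimizer for $h$ passes the test in Step 4.
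\end{proof}

\subsection{Building a reservoir of light components}

We now apply \textsc{CutOrFree} to the hierarchy of Section~\ref{sec:pieces}. Freed nodes can replace the light pieces only if they lie outside $S^*$, and the algorithm cannot test this. It therefore tries to free more weight than $S^*$ can hold. If this is impossible at some scale, most of the light pieces lie in a small known region, where one more flow per level frees nearly all of them.

\begin{lemma}\label{lem:reservoir}
Suppose that $k\le\alpha^2/2$. In polynomial time we can list at most $k+1$ hyperedge sets, each of weight $O(L^2\alpha\rho)$, such that one of them, $Y$, has the following property. Let $Z$ be the set of nodes freed by $Y$. The light home clusters can be divided into families $\cS_1$ and $\cS_2$ with
\[
\sum_{K\in\cS_1}\pi(P_K\setminus Z)\le L\alpha
\qquad\text{and}\qquad
\sum_{K\in\cS_2}\pi(K)\le\max\{L\alpha,\ \pi(Z\setminus S^*)\}.
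\]
\end{lemma}
\begin{proof}
Given $Q$, call a light cluster \emph{live} if $\pi(K\cap Q)\le\pi(K)/8$, and \emph{spent} otherwise.

\emph{Runs.} For each scale $\sigma\in\{\alpha,2\alpha,4\alpha,\dots\}$ with $\sigma\le2k$, perform a separate run starting from $Q=\emptyset$. In each round, try \textsc{CutOrFree} on the live clusters of each level $1,\dots,L$. As soon as it returns a batch $(Y,B)$, add $B$ to $Q$ and begin a new round. Collect consecutive batches into \emph{bundles}, closing a bundle when its node weight reaches $4L\sigma$. By~\eqref{eq:batch}, a bundle has node weight at most $6L\sigma$ and hyperedge weight at most $900L\alpha\rho$.

The run \emph{completes} when it has closed $\lfloor k/(2L\sigma)\rfloor+1$ bundles. It \emph{stalls} if all levels fail in some earlier round. At all times,
\[
\pi(Q)\le3k+6L\sigma\le15Lk.
\]
We declare the first scale greater than $2k$ to stall with $Q=\emptyset$. Let $\sigma^*$ be the smallest stalling scale, and let $Q$ be its final set. Define $\cS_1$ and $\cS_2$ to be the spent and live home clusters, respectively.

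\emph{Live clusters.} At each level, the members of $\cS_2$ have total weight less than $\sigma^*$. If $\sigma^*>2k$, this holds because all home clusters together weigh at most $8k/7$. Otherwise, apply Lemma~\ref{lem:free} with these members as $\cG$ and the union of their pieces as $U$. Lemma~\ref{lem:pieces} gives $\sep_\cK(U)\le\rho$, so a weight of $\sigma^*$ or more would have prevented the stall. Thus
\begin{equation}\label{eq:live}
\sum_{K\in\cS_2}\pi(K)<L\sigma^* .
\end{equation}

\emph{Spent clusters.} Let $\cK_i$ be the family of spent clusters at level $i$. Their total weight is at most $8\pi(Q)\le60L\alpha^2$. Let $A_i$ be the minimizer in $G(H,\cK_i,(\rho/\alpha)\pi)$, and put $Y_1=\bigcup_i\partial_{\cK_i}(A_i)$. This set frees every $A_i$, and Lemma~\ref{lem:flow} gives $w(Y_1)\le60L^2\alpha\rho$. Let $U_i$ be the union of the pieces of the members of $\cS_1$ at level $i$. Since $\sep_{\cK_i}(U_i)\le\rho$, the same lemma gives $\pi(U_i\setminus A_i)\le\alpha$. The required bound for $\cS_1$ therefore holds for every $Y\supseteq Y_1$.

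\emph{The list.} If $\sigma^*=\alpha$, list only $Y_1$. The bound for $\cS_2$ follows from~\eqref{eq:live}. Otherwise the run at scale $\sigma^*/2$ completed. For each of its bundles, list the union of $Y_1$ with the hyperedges of that bundle. There are more than $k/(L\sigma^*)$ bundles, and their node sets are disjoint. Some bundle therefore has node weight less than $L\sigma^*$ inside $S^*$. Its total node weight is at least $2L\sigma^*$, so its entry in the list satisfies $\pi(Z\setminus S^*)>L\sigma^*$. Now use~\eqref{eq:live} again.
\end{proof}

\section{Hypergraph Bisection Algorithms}

The reservoir contains enough weight to replace the light pieces, but its components may have the wrong sizes. We show that keeping a few parts of the original solution corrects the total. Those parts can then be paid for one at a time in a cut tree.

\subsection{Restoring exact balance}\label{sec:exchange}

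\begin{lemma}\label{lem:sums}
Let $a_1,\dots,a_\alpha$ and $b_1,\dots,b_q$ be positive integers with $b_j\le\alpha$ for all $j$ and $\sum_jb_j\ge\sum_ia_i$. Then some nonempty subcollection of the $a_i$ has the same sum as a subcollection of the $b_j$.
\end{lemma}
\begin{proof}
For each of the $\alpha+1$ prefix sums of $a$, including the empty one, take the first prefix sum of $b$ that is at least as large. The excess lies in $\{0,\dots,\alpha-1\}$. Two prefixes of $a$ have the same excess, and subtracting one from the other gives the subcollections.
\end{proof}

Fix the set $Y$ promised by Lemma~\ref{lem:reservoir}, and let $H'=H-Y$. The set $Z$ is the union of the light components of $H'$. In particular, $\cut_{H'}(A\setminus Z)\le\cut_{H'}(A)$ for every $A$.

For a cluster $K$, form $H_K$ from $H'$ by contracting all nodes outside $K\setminus Z$ into a root $z$. If there are no such nodes, add an isolated root. Subsets of $K\setminus Z$ have the same cut value in $H_K$ and in $H'$. Let $T_K$ be a Gomory--Hu tree of $H_K$, rooted at $z$.

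\begin{lemma}\label{lem:exchange}
There is a set $S$ with $\pi(S)=k$, contained in the union of $Z$ and the home clusters, such that:
\begin{enumerate}[label=(\alph*),itemsep=0pt]
\item $S\cap(K\setminus Z)=P_K\setminus Z$ for every heavy home cluster $K$.
\item $\sum_C\cut_{H'}(S\cap C)\le\rho$, where $C$ ranges over the light components of $H'$.
\item $\sum_K\cut_{T_K}(S\cap(K\setminus Z))\le5L\alpha\rho$, where $K$ ranges over the light home clusters.
\end{enumerate}
\end{lemma}
\begin{proof}
Start with $S$ equal to the union of all pieces. For a light home cluster $K$, the set $S\cap(K\setminus Z)$ divides $T_K$ into maximal subtrees that lie entirely inside or entirely outside it. Call those inside \emph{blocks}. Call those outside \emph{holes}, except for the one containing $z$. Each cut tree edge is the parent edge of exactly one block or hole. By Lemma~\ref{lem:pieces}, each such edge has weight at most $\rho$.

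We modify $S$ in four ways: adding a hole, deleting a block, deleting all of $S\cap K$ for a light home cluster $K$, and adding an entire light component of $H'$. None of these operations cuts a new tree edge, increases the number of blocks, or increases the number of holes. All of them preserve (a).

First add holes of weight zero and delete blocks of weight zero until none remain. This terminates because each operation removes an edge from a tree cut. From now on every block and hole has positive weight. By Lemma~\ref{lem:reservoir}, the clusters of $\cS_1$ have at most $L\alpha$ blocks in total.

\emph{Reducing the number of holes.} Call a light home cluster \emph{active} until we delete $S\cap K$. During this phase, an active cluster keeps all positive-weight nodes of its piece in $S$. Its holes thus have total weight at most $\pi(K)/8\le\pi(S\cap K)$, and there are fewer than $\alpha$ of them.

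Suppose there are at least $3\alpha$ holes. Divide the active clusters into two groups, each with at least $\alpha$ holes. Name the groups so that the first contains no more of the weight of $S$ than the second. Let the $a_i$ be the weights of $\alpha$ holes in the first group. Let the $b_j$ be the numbers $\pi(S\cap K)$ in the second. These satisfy the hypotheses of Lemma~\ref{lem:sums}. Add the selected holes, and delete $S\cap K$ for the selected clusters. This preserves $\pi(S)$ and reduces the number of holes. Repeat until fewer than $3\alpha$ holes remain.

\emph{Reducing the number of blocks.} If the clusters of $\cS_2$ have total weight at most $L\alpha$, they have at most $L\alpha$ blocks, and we stop. Otherwise their total weight is at most $\pi(Z\setminus S^*)$. So far $S\cap Z\subseteq S^*$, and hence
\begin{equation}\label{eq:inv}
\pi(Z\setminus S)\ \ge\ \text{the total weight of the blocks in the clusters of }\cS_2 .
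\end{equation}
While these clusters have at least $\alpha$ blocks, let the $a_i$ be the weights of $\alpha$ of them. Let the $b_j$ be the positive values of $\pi(C\setminus S)$ over light components $C$. By~\eqref{eq:inv}, Lemma~\ref{lem:sums} applies. Delete the selected blocks and add the selected components in full. This preserves $\pi(S)$. It also preserves~\eqref{eq:inv}, since both sides decrease by the same amount.

At the end there are at most $3\alpha$ holes and at most $2L\alpha$ blocks, which proves (c). There is a union of pieces $S'$ such that every light component $C$ satisfies $S\cap C=C$ or $S\cap C=S'\cap C$. The sum in (b) is therefore at most $\cut_H(S')\le\rho$.
\end{proof}

\subsection{The approximation algorithm}

Define
\[
c=\frac{3-\sqrt5}{2},\qquad r(x)=x^c\ell^{12},
\]
and note that $(1-c)^2=c$. The function $r(x)$ is increasing, while $r(x)/x$ is decreasing. Algorithms~\ref{alg:small} and~\ref{alg:exact} call each other. The first handles small targets, and the second reduces an arbitrary target to small ones. In both, $\Lambda$ ranges over the powers of two from $1$ to $2w(E)$. Both also compute the solution of Lemma~\ref{lem:base} and return the best set found. They are therefore exact when the optimum is zero.

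\begin{algorithm}[t]
\caption{\textsc{SmallCut}$(H,\pi,k,\alpha)$}\label{alg:small}
\smallskip
For each $\Lambda$, build the hierarchy of Section~\ref{sec:pieces} and the list of Lemma~\ref{lem:reservoir}. For each $Y$ in the list, define $H'$, $Z$, $H_K$, and $T_K$ as in Section~\ref{sec:exchange} and do the following.
\begin{enumerate}[itemsep=2pt,leftmargin=18pt]
\item For each light component $C$ of $H'$ and each $j\le\pi(C)$, find a \emph{candidate} subset of $C$ of weight $j$ using Lemma~\ref{lem:base}. For $j=0$, use the empty set.
\item For each cluster $K$ with $\pi(K)\le2k$ and each $j\le\pi(K\setminus Z)$, find a candidate subset of $K\setminus Z$ of weight $j$.
\begin{itemize}[itemsep=0pt]
\item If $K$ is light, minimize $\cut_{T_K}$ with the root forbidden.
\item If $K$ is heavy, give the root weight $\pi(K\setminus Z)+1$ and call \textsc{ExactCut} on $H_K$ with target $j$.
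\end{itemize}
\item Choose one candidate for each light component and one for each member of a family of disjoint clusters. Among choices of total weight $k$, minimize the sum of the values $\cut_{H'}$ of the candidates. Record their union.
\end{enumerate}
\end{algorithm}

Step 3 of Algorithm~\ref{alg:small} is a knapsack dynamic program over the light components and the tree of clusters. In Step 2, the root of a heavy cluster is too heavy to appear in a solution.

\begin{lemma}\label{lem:small}
Suppose that $n\le\alpha^3$ and $k\le\alpha^2/2$. Suppose also that \textsc{ExactCut} has ratio at most $r(x)$ on instances of total weight $x\le4k+1$. Then \textsc{SmallCut} has ratio
\[
O\!\left(\ell^5\Bigl(\alpha+\frac{k\,r(\alpha)}{\alpha}\Bigr)\right).
\]
\end{lemma}
\begin{proof}
Let $S^*$ be optimal, with positive cut value. Consider the choice of $\Lambda$ with $\cut_H(S^*)\le\Lambda<2\cut_H(S^*)$ and the set $Y$ promised by Lemma~\ref{lem:reservoir}. Let $S$ be given by Lemma~\ref{lem:exchange}. One feasible choice in Step 3 takes the candidate of weight $\pi(S\cap C)$ for each light component $C$, and the candidate of weight $\pi(S\cap(K\setminus Z))$ for each home cluster $K$.

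By Lemmas~\ref{lem:base} and~\ref{lem:exchange}(b), the candidates for the components cost at most $\alpha\rho$ in total. By Lemma~\ref{lem:exchange}(c), those for the light home clusters cost at most $5L\alpha\rho$. For a heavy home cluster $K$, the set $P_K\setminus Z$ is a solution of cost at most $\rho$ in an instance of total weight at most $2\pi(K)+1$. The candidates for the heavy home clusters thus cost at most
\[
\rho\sum_Kr(2\pi(K)+1)\le\rho\,\frac{r(\alpha)}{\alpha}\sum_K3\pi(K)\le4k\rho\,\frac{r(\alpha)}{\alpha}.
\]
The cut value in $H$ of the recorded union is at most $w(Y)$ plus the sum of the candidate costs. The lemma follows from $w(Y)=O(L^2\alpha\rho)$, $L=O(\ell)$, and $\rho=O(\ell^3\Lambda)$.
\end{proof}

\begin{algorithm}[t]
\caption{\textsc{ExactCut}$(H,\pi,k)$}\label{alg:exact}
\smallskip
If $n\le r(n)$, return the solution of Lemma~\ref{lem:base}. Otherwise set $\alpha=\lceil n^c\ell^6\rceil$ and $\kappa=\gamma n/\alpha$, and do the following for each $\Lambda$.
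\begin{enumerate}[itemsep=2pt,leftmargin=18pt]
\item Apply Lemma~\ref{lem:decomp} with $\theta=\alpha\Lambda/n$.
\item For each cluster $K$ and each integer $j\le\kappa$, call \textsc{SmallCut}$(H[K],\pi,j,\alpha)$. Use the result and its complement in $K$ as candidates. For $j=0$, use $\emptyset$ and $K$.
\item By dynamic programming, choose one candidate per cluster with total weight $k$, minimizing the sum of the values $\cut_{H[K]}$. Record their union.
\end{enumerate}
\end{algorithm}

\begin{theorem}\label{thm:main}
\textsc{ExactCut} runs in polynomial time and, with high probability, approximates Problem~\ref{prob} within a factor
\[
r(n)=O\bigl(n^{(3-\sqrt5)/2}\log^{12}N\bigr).
\]
\end{theorem}
\begin{proof}
We prove the ratio by induction on $n$. The running time is treated in Section~\ref{sec:time}. If $n\le r(n)$, Lemma~\ref{lem:base} suffices, so assume $n>r(n)$. Since $3c>1$, $\gamma=O(\ell)$, and $\ell$ is at least a large constant, we have
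\begin{equation}\label{eq:params}
n\le\alpha^3,\qquad\kappa\le\alpha^2/2,\qquad4\kappa+1\le n^{1-c}\le n^{2/3}.
\end{equation}
By induction, Lemma~\ref{lem:small} applies to every call of \textsc{SmallCut}.

Let $S^*$ be optimal, with positive cut value, and consider $\Lambda$ with $\cut_H(S^*)\le\Lambda<2\cut_H(S^*)$. By Lemma~\ref{lem:decomp}(b) with $S=V$, the hyperedges contained in no cluster weigh at most $\ell\alpha\Lambda$. By Lemma~\ref{lem:decomp}(a), the lighter of $K\cap S^*$ and $K\setminus S^*$ has weight at most $\gamma\Lambda/\theta=\kappa$ in every cluster $K$.

Each cluster therefore has a candidate of weight exactly $\pi(K\cap S^*)$. Its cost is at most $\cut_{H[K]}(K\cap S^*)$ times the ratio of \textsc{SmallCut}. These cut values sum to at most $\cut_H(S^*)$. The overall ratio is consequently
\[
O\!\left(\ell^5\Bigl(\alpha+\frac{\kappa\,r(\alpha)}{\alpha}\Bigr)\right).
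\]
Using $\alpha\ge n^c\ell^6$ and $(1-c)^2=c$, we obtain
\[
\frac{\kappa\,r(\alpha)}{\alpha}=\gamma n\,\alpha^{c-2}\ell^{12}
\le\gamma\,n^{(1-c)^2}\ell^{6c}=O(n^c\ell^4).
\]
The ratio is thus $O(n^c\ell^{11})$, with a constant that does not depend on $\ell_0$. For large enough $\ell_0$, this is at most $n^c\ell^{12}=r(n)$.
\end{proof}

\subsection{Runtime analysis}\label{sec:time}

Apart from its recursive calls, an invocation of \textsc{ExactCut} takes polynomial time. In particular, each successful round in Lemma~\ref{lem:reservoir} increases the integer $\pi(Q)$, so a run has at most $n+1$ rounds.

An invocation of total weight $n$ recurses only when $n>\ell^{12}$. Its recursive calls are indexed by two choices of $\Lambda$, two clusters, two targets, and one entry of a list. Since clusters have positive weight, there are $n^{O(1)}$ such calls. By~\eqref{eq:params}, each has total weight at most $n^{2/3}$. The recursion tree therefore has size
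\[
\prod_{d\ge0}n^{O((2/3)^d)}=n^{O(1)} .
\]
Passing to a recursive instance adds at most one node and never adds hyperedges or hyperedge weight. Every instance thus has size $O(N)$, and the total running time is polynomial.

\subsection{Extensions}\label{sec:ext}

\textbf{Arbitrary hyperedge weights.}
Guess the weight $w_0$ of the heaviest hyperedge cut by an optimal solution. Contract all heavier hyperedges, adding the weights of merged nodes. Round the other hyperedge weights up to multiples of $w_0/|E|$. This at most doubles the optimum, and after scaling all weights are integers at most $|E|$. When $\pi\equiv1$, a cut sparsifier~\cite{ckn} first reduces the number of hyperedges to $O(n\log n)$ at a constant-factor loss.

\begin{corollary}\label{cor:bisection}
Minimum bisection in weighted hypergraphs with $n$ nodes has a randomized polynomial-time $O(n^{(3-\sqrt5)/2}\log^{12}n)$-approximation.
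\end{corollary}

\textbf{Generalized cut functions.}
In the model of~\cite{vbk,veldt}, splitting a hyperedge $e$ into $A$ and $e\setminus A$ incurs a penalty that depends only on $|A|$. The penalty is nonnegative, symmetric, submodular, and zero when $e$ is uncut.

\begin{corollary}
Corollary~\ref{cor:bisection} also holds for cardinality-based submodular cut functions.
\end{corollary}
\begin{proof}
Each penalty is a nonnegative combination of the functions $\min\{|A|,|e\setminus A|,b\}$ for integers $1\le b\le|e|/2$, with efficiently computable coefficients~\cite{vbk}. Fix one such function. Sample a subset of $e$ by including each node independently with probability $1/b$. If $1\le a=|A|\le|e|/2$, then $A$ cuts the sample with probability
\[
\bigl(1-(1-1/b)^{a}\bigr)\bigl(1-(1-1/b)^{|e|-a}\bigr).
\]
This lies between $\min\{a,b\}/(3b)$ and $\min\{a,b\}/b$. Take $M=O(b(|e|+\log(n|E|)))$ independent samples as ordinary hyperedges, each of weight $b/M$. By a Chernoff bound and a union bound over all $A\subseteq e$, their cut function approximates the given function within a constant factor with high probability. Apply Corollary~\ref{cor:bisection} to the resulting hypergraph.
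\end{proof}

\textbf{Vertex bisection.}
Given a graph with an even number $n$ of vertices and nonnegative vertex costs, \emph{minimum vertex bisection} asks for a partition $(A,X,B)$ of the vertices with $|A|,|B|\le n/2$ and no edge between $A$ and $B$. The goal is to minimize the cost of $X$.

\begin{corollary}
Minimum vertex bisection has a randomized polynomial-time $O(n^{(3-\sqrt5)/2}\log^{12}n)$-approximation.
\end{corollary}
\begin{proof}
Create a node of weight one for each vertex and a node of weight zero for each edge. For each vertex $v$, create a hyperedge $e_v$ containing $v$ and its incident edges, weighted by the cost of $v$. Set $k=n/2$.

Given $S$ with $\pi(S)=k$, let $X$ consist of the vertices whose hyperedges are cut. Divide the other vertices according to their side of $S$. This is a vertex bisection of the same cost, because the hyperedges of adjacent vertices share a node. Conversely, given $(A,X,B)$, let $S$ contain $A$, all edges incident to $A$, and $n/2-|A|$ vertices of $X$. Only hyperedges $e_v$ with $v\in X$ can be cut. The two optima are therefore equal. Apply Theorem~\ref{thm:main} after rounding the hyperedge weights as above.
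\end{proof}

\section{Discussion}

We have shown that hypergraph bisection can be approximated polynomially better than $\sqrt n$ without relaxing the balance constraint. We have not determined the optimal exponent, which lies between $1/4$ and $(3-\sqrt5)/2$ under the conjecture used in~\cite{rss}. In our analysis, the light pieces impose only the requirement $\alpha\gtrsim n^{1/3}$. The larger exponent comes from the heavy pieces, since each is approximated separately even when many of them share the same cut hyperedges. Exploiting this sharing is a natural next step. The algorithm has not been implemented, and its nested enumeration gives a polynomial running time of high degree. Finding a practical version is another open direction.

\end{document}
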